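\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}\par}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Semilinear heat control from measurable sets]{Global Controllability of Semilinear Heat Equations from Measurable Sets up to the Critical Growth}
\author{Claude}
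\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the semilinear heat equation is globally controllable to
trajectories, and approximately controllable, whenever its nonlinearity
satisfies $|f'(s)|\le L\log^2(2+|s|)$. This holds in every dimension and every
time, with bounded controls on an arbitrary measurable spatial set of positive
measure. No sign, symmetry or further regularity of $f$ is required. For this
class, the result settles the range $3/2\le p\le2$ of logarithmic exponents
left open by Fern\'andez-Cara and Zuazua. The exponent $2$ is optimal.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}

Throughout, $\Omega\subset\R^n$, $n\ge1$, is a bounded connected open set of
class $C^2$, $T>0$, and $Q=\Omega\times(0,T)$. We study the control system
\begin{equation}\label{system}
 \begin{cases}
  \partial_ty-\Delta y+f(y)=h&\text{in }Q,\\
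  y=0&\text{on }\partial\Omega\times(0,T),\\
  y(\cdot,0)=y_0&\text{in }\Omega.
 \end{cases}
\end{equation}
The function $f:\R\to\R$ is locally Lipschitz and, for some $L\ge1$,
\begin{equation}\label{growth}
 |f'(s)|\le L\log^2(2+|s|)\qquad\text{for almost every }s\in\R.
\end{equation}
Without control, solutions may blow up. A \emph{trajectory} is a pair $(y,h)$
of bounded functions on $Q$ which solves \eqref{system} with some
$y_0\in L^\infty(\Omega)$. We call $h$ its source.

\begin{theorem}\label{thm-exact}
Assume \eqref{growth}, and let $\omega\subset\Omega$ be measurable with
$|\omega|>0$. For every $y_0\in L^\infty(\Omega)$ and every trajectory
$(y^*,0)$, there is a trajectory $(y,h)$ such that
\[
 y(0)=y_0,\qquad y(T)=y^*(T),\qquad h=0\ \text{ outside }\omega\times(0,T).
\]
In particular, if $f(0)=0$, then \eqref{system} is globally null controllable
from $\omega$ in every time.
\end{theorem}

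For open $\omega$, local controllability goes back to \cite{FI}, and global
null controllability for $f(s)=o(|s|\log|s|)$ to \cite{FC}. Fern\'andez-Cara
and Zuazua \cite{FCZ} reached $f(s)=o(|s|\log^{3/2}|s|)$; see also \cite{Ba}.
They showed that null controllability fails in every time for
\[
 f_p(s)=\int_0^{|s|}\log^p(1+\sigma)\,\mathrm d\sigma
\]
when $p>2$ and $\omega$ is not dense, and they left the range $3/2\le p\le2$
open. Le Balc'h \cite{LB} proved null controllability in sufficiently large
time for $p<2$, under a sign condition on $f$. He recorded the small-time
problem and the case of $f_2$ as open. To our knowledge, these are the best
results in the literature. Theorem~\ref{thm-exact} shows that, for nondense
$\omega$, the equation with $f_p$ is null controllable exactly when $p\le2$.
It also applies to nonlinearities with no asymptotic profile, such as
$s\log^2(2+|s|)\sin\log(2+|s|)$.

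Measurable control sets were treated for the free heat equation in
\cite{AEWZ}. For bounded space--time potentials they were treated by Zhu
\cite{Zh} on an interval, and by Wang and Zhang \cite{WZ} in every dimension.
The observability theorem of \cite{WZ} yields local controllability of
\eqref{system}, but it does not give the dependence on the potential that a
superlinear $f$ requires. We use that theorem, and one of the local estimates
behind it, as tools. The global step is the following result. Here
$C_0(\Omega)$ is the space of continuous functions on $\overline\Omega$ that
vanish on $\partial\Omega$.

\begin{theorem}[Approximate controllability]\label{thm-approx}
Assume \eqref{growth}, and let $\omega\subset\Omega$ be measurable with
$|\omega|>0$. For all $y_0\in L^\infty(\Omega)$, $y_1\in C_0(\Omega)$ and
$\varepsilon>0$, there is a trajectory $(y,h)$ such that
\[
 y(0)=y_0,\qquad \norm{y(T)-y_1}_\infty\le\varepsilon,\qquad
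 h=0\ \text{ outside }\omega\times(0,T).
\]
\end{theorem}

No uncontrolled solution is assumed to exist up to time $T$. The exponent is
again optimal: for $f(s)=s\log^p(1+|s|)$ with $p>2$, solutions obey bounds
away from $\overline\omega$ that do not depend on the control \cite{AT}.

We point out two limits of these results. First, \eqref{growth} bounds $f'$,
whereas the logarithmic condition in \cite{FCZ} bounds $f$. We do not treat
nonlinearities that oscillate faster than \eqref{growth} allows. Second, the
proof uses that $f$ does not depend on $(x,t)$ and that the control set is a
product $\omega\times(0,T)$.

\subsection{Main difficulties and proof strategy}

The classical argument regards $a=f(y)/y$ as a bounded space--time potential
and uses the control cost $\exp(C\norm a_\infty^{2/3})$. If
$\log\norm y_\infty\approx K$, then $\norm a_\infty\approx K^p$, and the
argument closes only when $2p/3<1$. For systems, the exponent $2/3$ is
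optimal \cite{DZZ}, by Meshkov's construction \cite{Me}. We therefore use no
estimate for general large potentials. Instead, we build a trajectory along
which the potential is radial wherever it is large.

We begin with any path from $y_0$ to $y_1$, whose source is spread over
$\Omega$. We move this source toward $\omega$ along a chain of balls, as poles
are moved in Runge's theorem. One step replaces the source in a ball by a
source in a much smaller concentric ball.

In the spirit of Coron's return method \cite{Co}, this step adds a large
auxiliary solution $Y$ which starts and ends at zero. It is radial, negligible
outside a ball of radius $\rho(t)$, and rapidly oscillating inside. The
correction $z$ that removes the source is exponentially smaller than $Y$.
Hence, up to an error that averages out, $z$ solves a linear equation with the
radial potential $f(Y+1)-f(Y)$. Spherical harmonics reduce this equation to
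one space variable.

Both $Y$ and $z$ come from a single existence result,
Proposition~\ref{prop-waves}. A real wave $\re\e^\psi$ in one space variable
has only two resonant frequencies, and they are conjugate. The resonant part
of any small real perturbation can therefore be absorbed into the complex
phase $\psi$. This idea is related to the similarity principle of Bers and
Vekua \cite{Ve}, and the kernels are those of complex geometric optics
\cite{SU}. Increasing the frequency from one thin strip to the next allows us
to reach $p=2$.

Finally, the source is concentrated in a ball so small that the nonlinearity
is harmless at its scale. There the local estimates of \cite{WZ} transfer it
to the measurable set.

\subsection{Notation}

We put $P=\partial_t-\Delta$, $q=n+3$, $B_r=B_r(0)$ and
$\Pcal_r(x,t)=B_r(x)\times(t-r^2,t]$. Equations are understood in
distributions. We use three standard facts.

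\emph{Interior estimates.} If $Pu+au=F$ in $\Pcal_r$ and $r^2|a|\le1$, then
\begin{equation}\label{interior}
 \sup_{\Pcal_{r/2}}(|u|+r|\nabla u|)
 \le Cr^{-(n+2)/2}\norm u_{L^2(\Pcal_r)}+Cr^2\norm F_{L^\infty(\Pcal_r)}.
\end{equation}

\emph{Stability.} Let $(\bar y,\bar h)$ be a trajectory and let $h$ be bounded.
If $\norm{y_0-\bar y(0)}_\infty+\norm{h-\bar h}_{L^q(Q)}$ is small enough, then
\eqref{system} has a bounded solution $y$, and $\norm{y-\bar y}_\infty$ is at
most a constant times that quantity.

\emph{Kakutani's theorem.} Let $\mathcal K$ be a nonempty compact convex
subset of a locally convex space. A map from $\mathcal K$ to its nonempty
convex subsets with closed graph has a fixed point.

\section{Reduction to the concentration of a source}

The main theorems follow from the next statement, whose proof occupies
Sections~\ref{sec-waves} and~\ref{sec-radial}.

\begin{theorem}[Concentration of a source]\label{thm-conc}
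There is $R_*=R_*(n,L)>0$ with the following property. Let $0<R\le R_*$ and
$\overline B_{4R}(x_0)\subset\Omega$. Let $(\bar y,\bar h)$ be a trajectory and
let $\varepsilon>0$. Then there are arbitrarily small $r_*>0$ and trajectories
$(y,h)$ such that
\begin{gather*}
 y(0)=\bar y(0),\qquad \norm{y(T)-\bar y(T)}_\infty\le\varepsilon,\qquad
 \norm y_\infty+\norm h_\infty\le\exp(r_*^{-1/20}),\\
 h=\bar h\ \text{ outside }B_R(x_0),\qquad
 h=0\ \text{ in }B_R(x_0)\setminus B_{r_*}(x_0).
\end{gather*}
\end{theorem}

\subsection{Two local estimates for bounded potentials}

\begin{lemma}\label{lem-prop}
Let $|a|\le1$ and $\Lambda\ge2$. Suppose that $Pu+au=0$ in $\Pcal_{10}(0,0)$
and $\sup|u|\le\e^\Lambda\norm{u(0)}_{L^2(B_1)}$. If $E\subset B_1$ is
measurable, $0<\nu\le1/2$ and $|E|\ge\nu$, then
\begin{equation}\label{prop}
 \norm{u(0)}_{L^2(B_1)}\le\nu^{-C\Lambda^3}\norm{u(0)}_{L^1(E)},\qquad C=C(n).
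\end{equation}
\end{lemma}
\begin{proof}
We may assume $u\ne0$. Put
\[
 \lambda_x=C\log\biggl(C\int_{\Pcal_4(x,0)}u^2\Big/\int_{B_1(x)}u(0)^2\biggr).
\]
The doubling inequalities of \cite[Theorems 2 and 3]{EFV} state that
\begin{align}
 \int_{B_{2r}(x)}u(0)^2&\le\e^{\lambda_x}\int_{B_r(x)}u(0)^2,
   &&r\le1/2,\label{efv1}\\
 \int_{\Pcal_{2r}(x,0)}u^2&\le\e^{\lambda_x\log\lambda_x}\int_{\Pcal_r(x,0)}u^2,
   &&r\le\lambda_x^{-1/2}.\label{efv2}
\end{align}
We have $\lambda_0\le C\Lambda$. Applying \eqref{efv1} along four steps of
length at most $1/2$ gives $\lambda_x\le C\Lambda$ for all $x\in B_2$.
Iterating \eqref{efv1}, we get
\begin{equation}\label{mass}
 \norm{u(0)}_{L^2(B_r(x))}\ge r^{C\Lambda}\norm{u(0)}_{L^2(B_1)},
 \qquad x\in B_2,\quad r\le1/2.
\end{equation}

Next we use \cite[Proposition 4.9]{WZ} in its rescaled form. Let $\mathcal C$
be a cube of half-side $\varrho\le1$. Suppose that doubling on cylinders, as in
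\eqref{efv2}, holds with constant $\e^D$, $D\ge2$, for radii at most
$C_n\varrho$ and centers within $C_n\varrho$ of $\mathcal C$. Then
\[
 \norm{u(0)}_{L^2(\mathcal C)}\le\e^{CD^2\log D}(C/\nu')^{CD^2}
 \norm{u(0)}_{L^2(F)}\qquad\text{if }F\subset\mathcal C,\ |F|\ge\nu'|\mathcal C|.
\]
By \eqref{efv2}, this applies with $\varrho=c\Lambda^{-1/2}$ and
$D=C\Lambda\log\Lambda$. On at least half of $E$ we have
$|u(0)|\le2\nu^{-1}\norm{u(0)}_{L^1(E)}$. This half has density at least $c\nu$
in some cube of half-side $\varrho$ that meets $B_1$. The last estimate on that
cube, together with \eqref{mass}, proves \eqref{prop}.
\end{proof}

\begin{lemma}\label{lem-local}
Let $E\subset B_1$ satisfy $|E|\ge|B_1|/2$. Let $\Lambda\ge2$, let $|a|\le1$ on
$\mathcal Z=B_{20}\times(0,200)$, and let $|F|\le\mathbf1_{B_1\times(0,1)}$.
There are functions $w,h,g$ with
\[
 (P+a)w=F+h\mathbf1_{E\times(0,1)}+g,\qquad
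 |w|+|h|\le\e^{C\Lambda^3},\qquad |g|\le C\e^{-\Lambda},
\]
where $w$ is continuous, $w(0)=0$, and $w,g$ vanish outside $B_{19}\times[0,199]$.
\end{lemma}
\begin{proof}
Put $\mathcal A=\mathcal Z\setminus(B_{12}\times(0,150))$. For
$k\in L^2(\mathcal A)$, let $\varphi$ solve
$-\partial_t\varphi-\Delta\varphi+a\varphi=k\mathbf1_{\mathcal A}$ in
$\mathcal Z$, with zero lateral and final data. The energy estimate and
\eqref{interior} give $|\varphi|\le C\norm k_2$ on $B_{10}\times(0,101)$. At
each $t\in(0,1)$, either
$\norm{\varphi(t)}_{L^2(B_1)}\le C\e^{-\Lambda}\norm k_2$, or
Lemma~\ref{lem-prop} applies with time reversed. Therefore
\[
 \biggl|\int F\varphi\biggr|\le
 \e^{C\Lambda^3}\norm\varphi_{L^1(E\times(0,1))}+C\e^{-\Lambda}\norm k_2 .
\]
The Hahn--Banach theorem provides $h$ with $|h|\le\e^{C\Lambda^3}$ such that
\[
 \biggl|\int(F+h\mathbf1_{E\times(0,1)})\varphi\biggr|\le C\e^{-\Lambda}\norm k_2
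 \qquad\text{for all }k.
\]
Let $w_0$ solve $(P+a)w_0=F+h\mathbf1_{E\times(0,1)}$ with zero lateral and
initial data. By duality, $\norm{w_0}_{L^2(\mathcal A)}\le C\e^{-\Lambda}$. We
multiply $w_0$ by a cutoff equal to one on $B_{15}\times[0,170]$ and supported
in $B_{19}\times[0,199)$. The commutator $g$ is bounded by \eqref{interior}.
\end{proof}

\subsection{Approximate controllability}

\begin{proof}[Proof of Theorem~\ref{thm-approx} from Theorem~\ref{thm-conc}]
\mbox{}\par
\step{Step 1. We move the source to a density point.}
We may assume $y_1\in C_c^\infty(\Omega)$. Take a smooth function $\lambda(t)$
equal to one near $0$ and to zero near $T$. Then
$\bar y=\lambda\e^{t\Delta}y_0+(1-\lambda)y_1$ and $\bar h=P\bar y+f(\bar y)$
form a trajectory from $y_0$ to $y_1$. We modify it finitely many times, each
time changing the final state by an arbitrarily small amount.

By stability, we may assume that $\bar h$ vanishes outside a compact subset of
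$\Omega$. Let $x_0\in\Omega$ be a density point of $\omega$. Since $\Omega$ is
connected, there are $R\le R_*$ and points $x_0,\dots,x_k$ such that
$\overline B_{4R}(x_i)\subset\Omega$, $|x_i-x_{i-1}|\le R/2$, and the balls
$B_R(x_i)$ cover that compact set. We apply Theorem~\ref{thm-conc} at
$x_k,\dots,x_1$ in this order, with $r_*<R/2$. The step at $x_i$ moves the
source from $B_R(x_i)$ into $B_R(x_{i-1})$. At the end, the source is
supported in $B_R(x_0)$.

By stability, we may also remove the source on $(T',T)$ for some $T'<T$. We
apply Theorem~\ref{thm-conc} at $x_0$ on $(0,T')$, and continue with zero
source, again by stability. For arbitrarily small $r$, this gives a trajectory
$(\hat y,\hat h)$ starting at $y_0$, with $\hat h$ supported in
$B_r(x_0)\times(0,T')$ and
\[
 \norm{\hat y(T)-y_1}_\infty\le\varepsilon/2,\qquad
 |\hat y|+|\hat h|\le\e^K,\qquad K=r^{-1/20}.
\]
Here $T'$ does not depend on $r$. We take $r$ so small that $\omega$ fills at
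least half of $B_r(x_0)$.

\step{Step 2. We transfer the source to $\omega$, up to a small error.}
Let $r^2|a|\le1$. We split $\hat h$ over time intervals of length $r^2$,
rescale, and apply Lemma~\ref{lem-local} with $\Lambda=K^3$ to each piece. The
resulting supports have bounded overlap. Their sum gives $w$, supported in
$\overline B_{20r}(x_0)\times[0,T'+200r^2]$, with $w(0)=0$ and
\begin{equation}\label{transfer}
 (P+a)w=-\hat h+h\mathbf1_\omega+g,\qquad
 |w|+|h|\le W:=\e^{C_1K^9},\qquad |g|\le\e^{-K^3/2}.
\end{equation}
By mollification, there is $f_1\in C^1$ with $|f_1-f|\le\e^{-K^3}$ and
$|f_1'|\le CK^{18}$ on $[-2W,2W]$. Let $\mathcal K$ consist of the continuous
$w$ with the above support, $w(0)=0$, $|w|\le W$ and $|Pw|\le W^2$. This set is
convex and compact in $C(\overline Q)$. For $w\in\mathcal K$, the potential
$a_w=\int_0^1f_1'(\hat y+\theta w)\,\mathrm d\theta$ satisfies $r^2|a_w|\le1$.

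We map $w$ to the set of all $w'\in\mathcal K$ which satisfy the equation in
\eqref{transfer} with $a=a_w$, for some $|h|\le W$ and $|g|\le\e^{-K^3/2}$. The
values are nonempty and convex, and the graph is closed. If $w$ is a fixed
point, then $y^\sharp=\hat y+w$ satisfies
\[
 Py^\sharp+f(y^\sharp)=h\mathbf1_\omega+g',\qquad |g'|\le3\e^{-K^3/2},\qquad
 y^\sharp(0)=y_0,\quad y^\sharp(T)=\hat y(T).
\]

\step{Step 3. We remove the error.}
Let $y$ solve \eqref{system} with source $h\mathbf1_\omega$. Put
$v=y-y^\sharp$ and $M(t)=\sup_{s\le t}\norm{v(s)}_\infty$. As long as $M\le1$,
\[
 |Pv|\le C\bigl(K^2+K^{18}\mathbf1_{B_{20r}(x_0)}\bigr)|v|+|g'|.
\]
The heat kernel at time $s$ has mass at most $Cr/\sqrt s$ on any ball of radius
$20r$. Duhamel's formula thus gives
\[
 M(t)\le CK^2\int_0^tM(s)\,\mathrm ds+CK^{18}rM(t)+C\e^{-K^3/2}.
\]
Since $K^{18}r=r^{1/10}$, the middle term can be absorbed. Gronwall's lemma
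yields $M\le C\exp(CK^2-K^3/2)$. For small $r$, the solution therefore exists
on $[0,T]$ and $M(T)\le\varepsilon/2$.
\end{proof}

\subsection{Controllability to trajectories}

\begin{proof}[Proof of Theorem~\ref{thm-exact}]
Let $M$ be the Lipschitz constant of $f$ on $\{|s|\le\norm{y^*}_\infty+2\}$.
By \cite[Theorem 1.1]{WZ}, solutions of $Pu+au=0$ on $\Omega\times(0,T/2)$,
with $|a|\le M$ and Dirichlet conditions, satisfy
\[
 \norm{u(T/2)}_{L^2(\Omega)}\le C\int_{\omega\times(0,T/2)}|u|,
 \qquad C=C(\Omega,T,M,|\omega|).
\]
By duality, for every such potential on $(T/2,T)$ and every
$v_0\in C_0(\Omega)$, there is a Dirichlet solution of
\begin{equation}\label{linear-null}
 Pv+av=h\mathbf1_\omega,\quad v(T/2)=v_0,\quad v(T)=0,\quad
 \norm v_\infty+\norm h_\infty\le C_2\norm{v_0}_\infty.
\end{equation}
Theorem~\ref{thm-approx} on $(0,T/2)$ lets us arrange that
$v_0=y(T/2)-y^*(T/2)$ satisfies $C_2\norm{v_0}_\infty\le1$.

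Let $f_k$ be mollifications of $f$ at scales $1/k$. Consider the functions $v$
with initial value $v_0$, zero lateral data, $|v|\le1$ and $|Pv|\le M+1$. They
form a compact convex set in the uniform norm. On this set we apply Kakutani's
theorem to \eqref{linear-null} with
$a=\int_0^1f_k'(y^*+\theta v)\,\mathrm d\theta$. We obtain $|v_k|,|h_k|\le1$
with $v_k(T)=0$ and
\[
 Pv_k+f_k(y^*+v_k)-f_k(y^*)=h_k\mathbf1_\omega .
\]
Along a subsequence, $v_k\to v$ uniformly and $h_k\to h$ weakly-$*$. Then
$y^*+v$ continues $y$ on $(T/2,T)$ and reaches $y^*(T)$.
\end{proof}

\section{Oscillating solutions in one space variable}\label{sec-waves}

In this section the variables are $(\xi,\tau)\in\R^2$. The constants $c$ and
$C$ are absolute.

\subsection{Strips and their weight}

Let $J$ be a large integer and put $N=400J$. We set $\xi_J=0$ and, for $j\ge J$,
\[
 \ell_j=\min\bigl\{J^32^{j-2J},\ J^{-1},\ 0.49(1-\xi_j)\bigr\},\qquad
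 \xi_{j+1}=\xi_j+\ell_j,\qquad I_j=[\xi_j,\xi_{j+1}).
\]
The strip $I_j$ will carry a wave of frequency comparable to $2^j$. Put
$K_j=2^j\ell_j$. Each of the three sequences in the minimum has consecutive
ratios in $[0.51,2]$. Hence
\begin{equation}\label{strips}
 0.51\le\frac{\ell_{j+1}}{\ell_j}\le2,\qquad
 1.02\le\frac{K_{j+1}}{K_j}\le4,\qquad
 J^3=K_J\le K_j\le\frac{2^j}J,\qquad \ell_j\le1-\xi_{j+1}.
\end{equation}
The first entry of the minimum exceeds one for $j\ge2J$, and the second can be
used at most $J$ times. So $\ell_j=0.49(1-\xi_j)$ for all $j\ge3J$. With
$r_*=1-\xi_N$, this gives
\begin{equation}\label{rstar}
 2^{-N}\le r_*\le0.51^{397J}\le2^{-385J},\qquad
 K_N\le2^{3J}1.02^{397J}\le2^{15J}.
\end{equation}

Let $\phi$ be the continuous function equal to $J^3$ for $\xi\le0$, with slope
$2^j$ on $I_j$. By \eqref{strips}, there is an absolute integer $m\ge2$ such that
\begin{equation}\label{weight}
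 K_j/4\le\phi\le52K_j\ \text{ on }I_j,\qquad
 \phi(\xi_{j+m})\ge8\phi(\xi_{j+1}).
\end{equation}

\subsection{A single modulated wave}

Put $\vartheta=\xi+2\tau$, so that $\e^{\xi+\mathrm i\vartheta}$ solves the heat
equation. The conjugated operators are
\[
 L_0=\partial_\tau-(\partial_\xi+1)^2,\qquad
 \mathcal D=\e^{-\mathrm i\vartheta}L_0\e^{\mathrm i\vartheta}
 =\partial_\tau-\partial_\xi^2-2(1+\mathrm i)\partial_\xi.
\]
The symbol of $L_0$ is $l(k)=k_1^2-1+\mathrm i(k_2-2k_1)$. It vanishes only at
$\pm k^0$, where $k^0=(1,2)$, and $|l(k^0+k)|\ge c|k|$ for $|k|\le1$. Fix a real
even $\chi\in C_c^\infty(B_1)$ equal to one near the origin. Let
$\mathsf M,\mathsf C,\mathsf K$ be the convolution kernels of the multipliers
\[
 \chi(k),\qquad \frac{\chi(k)}{l(k^0+k)},\qquad
 \frac{1-\chi(k-k^0)-\chi(k+k^0)}{l(k)}.
\]
Then $\mathsf M$ is a Schwartz function and $\mathsf K$ is real. For real $g$,
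\begin{equation}\label{kernels}
 \mathcal D\mathsf C=\mathsf M,\qquad
 L_0(\mathsf K*g)=g-2\re\bigl(\e^{\mathrm i\vartheta}\,
 \mathsf M*(\e^{-\mathrm i\vartheta}g)\bigr).
\end{equation}
The second multiplier is a compactly supported symbol of order $-1$ at the
origin. The third is a smooth parabolic symbol of order $-2$. Dyadic
decompositions therefore give, with $Z=(\xi,\tau)$,
\begin{equation}\label{kernel-bounds}
 |\partial^\alpha\mathsf C(Z)|\le C_\alpha(1+|Z|)^{-1-|\alpha|},\qquad
 \mathsf K,\ \partial_\xi\mathsf K\in L^1(\R^2).
\end{equation}

For a real $g$ and a complex $w$, we write $a=\re w$,
$\theta=\vartheta+\im w$, $v=\mathsf K*g$, and define
\begin{align*}
 U(g,w)&=\e^{\xi+a}(\cos\theta+v),\qquad
 W(g,w)=2\,\mathsf C*(\e^{-\mathrm i\theta}g),\\
 \mathcal E(g,w)&=2\re\bigl[\e^{\mathrm i\theta}\mathsf M*(\e^{-\mathrm i\theta}g)
  -\e^{\mathrm i\vartheta}\mathsf M*(\e^{-\mathrm i\vartheta}g)\bigr]
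  -\re(\e^{\mathrm i\theta}w_\xi^2)\\
 &\qquad-2a_\xi v_\xi+(a_\tau-a_{\xi\xi}-2a_\xi-a_\xi^2)v .
\end{align*}

\begin{lemma}\label{lem-wave}
There are absolute constants $C_1,\eta_0>0$ with the following property. Let
$\eta=\eta_0J^{-2}$ and $K\ge1$. Let $\mathcal B$ be a rectangle with $\xi$-side
at most $K$ and both sides at most $2^{6N}$. Suppose that
\begin{equation}\label{wave-set}
 |g|\le\eta\mathbf1_{\mathcal B},\qquad |w|\le C_1\eta JK,\qquad
 \norm{\partial^\alpha w}_\infty\le C_1\eta J\quad(1\le|\alpha|\le3).
\end{equation}
Then $W(g,w)$ satisfies the bounds imposed on $w$, and
$|\mathcal E(g,w)|\le\eta/2$. If moreover $w=W(g,w)$, then
\begin{equation}\label{wave-eq}
 (\partial_\tau-\partial_\xi^2)U(g,w)=\e^{\xi+a}\bigl(g+\mathcal E(g,w)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
The integrals over $\mathcal B$ of $(1+|Z-Z'|)^{-1}$ and $(1+|Z-Z'|)^{-2}$ are at
most $CJK$ and $CJ$. By \eqref{kernel-bounds}, this gives the bounds on $W$ and
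fixes $C_1$. Also $|v|+|v_\xi|\le C\eta$. The bracket in $\mathcal E$ equals
\[
 \int\mathsf M(Z-Z')\,\e^{\mathrm i(\vartheta(Z)-\vartheta(Z'))}
 \bigl(\e^{\mathrm i\im(w(Z)-w(Z'))}-1\bigr)g(Z')\,\mathrm dZ',
\]
which is at most $C\eta\norm{\nabla w}_\infty$ in modulus. Hence
$|\mathcal E|\le C\eta^2J^2\le\eta/2$ for small $\eta_0$. Finally,
\begin{align*}
 (\partial_\tau-\partial_\xi^2)\e^{\xi+\mathrm i\vartheta+w}
 &=\e^{\xi+a}\e^{\mathrm i\theta}(\mathcal Dw-w_\xi^2),\\
 (\partial_\tau-\partial_\xi^2)(\e^{\xi+a}v)
 &=\e^{\xi+a}\bigl(L_0v-2a_\xi v_\xi+(a_\tau-a_{\xi\xi}-2a_\xi-a_\xi^2)v\bigr).
\end{align*}
We add the real part of the first identity to the second. If $w=W(g,w)$, then
\eqref{kernels} turns the sum into \eqref{wave-eq}.
\end{proof}

\subsection{Superposition over the strips}

\begin{proposition}[Nondegenerate oscillating solutions]\label{prop-waves}
There is an absolute $\epsilon_0\in(0,1)$ such that the following holds for
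$0<\gamma\le1$ and $J\ge J_0(\gamma)$. Let $J\le j_0\le N$ and
$0<S\le2^{3N}$. Put $\Sigma=(\xi_{j_0},\xi_{N+2})\times(0,S)$ and
$k_j=\gamma2^j$. Let $G(\xi,\tau,u,p)$ be real, measurable in $(\xi,\tau)$ and
continuous in $(u,p)$, with
\begin{equation}\label{G-bound}
 |G|\le\epsilon_0J^{-2}\bigl(k_j^2|u|+k_j|p|\bigr)+\e^{\gamma\phi/2}
 \qquad\text{for }\xi\in I_j,\quad |u|\le\e^{3\gamma\phi/2}.
\end{equation}
Then there is a real function $u$, with $u$ and $u_\xi$ continuous, such that
\begin{equation}\label{u-bound}
 u_\tau-u_{\xi\xi}=G(\xi,\tau,u,u_\xi),\qquad
 |u|+|u_\xi|\le\e^{3\gamma\phi/2}\qquad\text{in }\Sigma.
\end{equation}
Moreover, suppose that $\xi_*\in I_j$ and
$\Pcal=\Pcal_{10/k_j}(\xi_*,\tau_*)\subset\Sigma$. Then there is
$A_*\ge\e^{\gamma\phi(\xi_*)/2}$ such that
\begin{equation}\label{nondeg}
 \sup_{\Pcal}|u_\xi|\le Ck_jA_*,\qquad
 k_j\int_{|\xi-\xi_*|<1/k_j}u_\xi(\xi,\tau_*)^2\,\mathrm d\xi\ge c\,k_j^2A_*^2.
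\end{equation}
\end{proposition}
\begin{proof}
\mbox{}\par
\step{Step 1. We define the ansatz.}
For $j_0\le j\le N+1$, choose a cutoff $0\le\chi_j(\xi)\le1$ which equals one
within distance $\ell_j/8$ of $I_j$ and vanishes beyond distance $\ell_j/4$. We
require $\ell_j|\chi_j'|+\ell_j^2|\chi_j''|\le C$. Put
$Z_j=(k_j(\xi-\xi_j),k_j^2\tau)$, and let $\mathcal B_j$ be the image of
$\Sigma\cap\{\xi\in\supp\chi_j\}$ under $Z_j$.

Let $\mathcal K$ be the set of families $(g_j,w_j)_j$ which satisfy
\eqref{wave-set} with $\mathcal B=\mathcal B_j$ and $K=2\gamma K_j$. We use the
weak-$*$ topology for $g_j$ and the $C^2_{\mathrm{loc}}$ topology for $w_j$. Then
$\mathcal K$ is convex, compact and metrizable. Let $\phi_j$ be the affine
function that agrees with $\phi$ on $I_j$, and set
\begin{gather*}
 u_j=\e^{\gamma\phi(\xi_j)}U(g_j,w_j)(Z_j),\qquad
 A_j=\exp\bigl(\gamma\phi_j+\re w_j(Z_j)\bigr),\\
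 u=\sum_j\chi_ju_j,\qquad A=\sum_j\chi_jA_j.
\end{gather*}
We have $|w_j|\le C\gamma K_j/J$ and $\phi_j\le\phi$ on $\Sigma$. At points of
$\Sigma$ where $\dist(\xi,I_j)\ge\ell_j/8$, the change of slope gives
$\phi_j\le\phi-K_j/16$. For large $J$ it follows that
\begin{equation}\label{envelope}
 \e^{\gamma\phi/2}\le A\le\e^{5\gamma\phi/4},\qquad
 A_j\le\e^{-\gamma K_j/20}A\ \text{ on }\supp\chi_j\cap\{\dist(\xi,I_j)\ge\ell_j/8\}.
\end{equation}
Consequently, $|u|\le2A$, and $|u_\xi|\le Ck_jA$ for $\xi\in I_j$. Since
$k_j\le2^{N+1}$ and $\phi\ge J^3$, the bound in \eqref{u-bound} holds for every
element of $\mathcal K$.

\step{Step 2. We solve the equation.}
On $\Sigma$ we define
\[
 H=\frac{G(\xi,\tau,u,u_\xi)+\sum_j(2\chi_j'\partial_\xi u_j+\chi_j''u_j)}
        {\sum_j\chi_jk_j^2A_j}.
\]
By \eqref{G-bound} and \eqref{envelope},
\[
 |H|\le C\epsilon_0J^{-2}+Ck_J^{-2}+C\e^{-\gamma J^3/20}\le\eta/2,
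\]
provided $\epsilon_0$ is a small absolute constant and $J$ is large. By
Lemma~\ref{lem-wave}, the map
\[
 (g_j,w_j)\longmapsto
 \Bigl(\mathbf1_{\mathcal B_j}\bigl(H\circ Z_j^{-1}-\mathcal E(g_j,w_j)\bigr),\
 W(g_j,w_j)\Bigr)
\]
sends $\mathcal K$ into itself. On the right, $g_j$ occurs only inside
convolutions, with kernels that are integrable over $\mathcal B_j$. Convergence
in $\mathcal K$ therefore gives bounded pointwise convergence of the images,
so the map is continuous. It has a fixed point by the Schauder--Tychonoff
theorem. At that point, \eqref{wave-eq} gives
\[
 (\partial_\tau-\partial_\xi^2)u_j=k_j^2A_jH
 \qquad\text{on }\Sigma\cap\{\chi_j>0\}.
\]
We multiply by $\chi_j$ and sum. The definition of $H$ then yields the equation
in \eqref{u-bound}.

\step{Step 3. We prove \eqref{nondeg}.}
Put $A_*=A(\xi_*,\tau_*)$. Only the waves with indices $j-1,j,j+1$ can be
present on $\Pcal$, and each of their amplitudes varies there by a bounded
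factor. By \eqref{envelope}, a wave whose cutoff is not identically one on
$\Pcal$ contributes $o(1)k_jA_*$ to $u_\xi$ as $J\to\infty$. For the others we
use $|\nabla w|\le C/J$ and $|v|+|v_\xi|\le C/J^2$. With
$\xi'=k_j(\xi-\xi_*)$ and $\tau'=k_j^2(\tau-\tau_*)$, we obtain on $\Pcal$
\[
 \frac{u_\xi}{k_jA_*}=\re\sum_\lambda c_\lambda\lambda\,
 \e^{\lambda\xi'+\lambda^2\tau'}+o(1),\qquad\sum_\lambda|c_\lambda|=1+o(1).
\]
Here $\lambda$ ranges over $\frac12(1+\mathrm i)$, $1+\mathrm i$ and
$2(1+\mathrm i)$. The six functions $\e^{\lambda\xi'}$,
$\e^{\bar\lambda\xi'}$ are linearly independent on $(-1,1)$. Both bounds in
\eqref{nondeg} follow.
\end{proof}

\section{A radial background and concentration of the source}\label{sec-radial}

We work in the setting of Theorem~\ref{thm-conc}, with $x_0=0$ and
$\varepsilon\le1$. We keep the notation of Section~\ref{sec-waves} and let
$J\to\infty$. Constants may now depend on all the data, but not on $J$. Since
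$\phi\ge J^3$, any factor $2^{CJ}$ is smaller than $\e^{c\phi}$ for large $J$.

\subsection{The radial solution}

Put $h_B=\bar h\mathbf1_{B_R}$. By stability, we may assume that $h_B$ vanishes
for $t$ outside a compact interval in $(0,T)$. Fix $\rho_0\in C_c^\infty(0,T)$
with $0\le\rho_0\le2R$ and $\rho_0=2R$ on that interval. We assume $R\le1/6$
and set
\[
 \rho=\rho_0+\frac{r_*}4,\qquad \xi=1-\frac{|x|}{\rho(t)},\qquad
 \tau=\int_0^t\rho(s)^{-2}\,\mathrm ds,\qquad
 \Ocal=Q\cap\{|x|>r_*/2\}.
\]
Then $\rho\le3R$ and $S=\tau(T)\le2^{3N}$. On $\Ocal$ we have $\xi<\xi_N$. The
set $\Ocal\cap\{\xi\ge0\}$ lies in $\overline B_{3R}\times\supp\rho_0$, and
$h_B$ is supported in $\{\xi\ge1/2\}$. In the new variables,
\begin{equation}\label{operator}
 \rho^2P=\partial_\tau-\partial_\xi^2+b\,\partial_\xi
 -\frac{\Delta_{\mathbb S^{n-1}}}{(1-\xi)^2},\qquad
 b=\rho\rho'(1-\xi)+\frac{n-1}{1-\xi}.
\end{equation}
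Put $L_1=10^4L$. By \eqref{growth}, \eqref{strips} and \eqref{weight}, for
$\xi\in I_j$ we have
\begin{equation}\label{coefficients}
 |b|^2+|b_\xi|+|b_\tau|\le C4^jJ^{-6},\qquad
 |f'(s)|\le L_1K_j^2\le L_14^jJ^{-2}\quad\text{if }|s|\le3\e^{3\phi/2}.
\end{equation}
We apply \eqref{interior} in the original variables on cylinders of radius
$\varrho=2^{-3N}$. On such a cylinder near $\Ocal\cap\{\xi\ge0\}$, the variable
$\xi$ changes by at most $C2^{-2N}$, and $\phi$ changes by at most one. These
estimates, and cutoffs in $\xi$ at the scales $\ell_j$, cost at most a factor
$2^{CJ}$.

Suppose that $9R^2L_1\le\epsilon_0$, and put $M_0=\e^{2\phi(\xi_{J+1})}$. By
\eqref{coefficients}, Proposition~\ref{prop-waves} applies with $\gamma=1$,
$j_0=J$ and
\[
 G=-bp-\rho^2M_0\bigl(f(u/M_0)-f(0)\bigr).
\]
On $I_J$, the solution satisfies $(|u|+|u_\xi|)/M_0\le\e^{-J^3}$. Let $Y$ be
$u/M_0$, cut off inside $I_J$ and extended by zero to $\xi\le0$. Then $Y$ is
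radial, $|Y|+|Y_\xi|\le2^{CJ}\e^{3\phi/2}$, $|Y|\le\e^{3\phi/2}$, and
\begin{equation}\label{Y-eq}
 PY+f(Y)-f(0)=g_Y\ \text{ in }\Ocal,\qquad |g_Y|\le\mathbf1_{\{\xi\in I_J\}}.
\end{equation}
We introduce the radial potential
\[
 V=\bigl(f(Y+1)-f(Y)\bigr)\mathbf1_{\{\xi\ge\xi_{J+m}\}},
 \qquad |V|\le L_1K_j^2\ \text{ on }I_j.
\]

\subsection{Averaging of the nonlinear remainder}

Since $f$ is only Lipschitz, $f(Y+\zeta)-f(Y)-V\zeta$ need not be small at any
given point. It is small on average, because $Y$ crosses its range rapidly.

\begin{lemma}\label{lem-average}
There is an absolute $c_0\in(0,1)$ such that the following holds for large $J$.
Let $J+m\le j<N$, $\xi_*\in I_j$ and $100\cdot4^{-j}<\tau_*<S$. Let $I$ be an
interval in $\{|\xi-\xi_*|<2^{-j},\ \xi\ge\xi_{J+m}\}$. If $\zeta$ is Lipschitz
on $I$ and $|\zeta|+|\zeta'|\le Z$, where $1\le Z\le\e^{K_j}$, then at time $\tau_*$
\[
 \biggl|\int_I\bigl(f(Y+\zeta)-f(Y)-V\zeta\bigr)\,\mathrm d\xi\biggr|
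 \le Z^2\e^{-c_0K_j}.
\]
\end{lemma}
\begin{proof}
\mbox{}\par
\step{Step 1. We show that $Y_\xi$ is large outside a small set.}
Put $A=A_*/M_0$, with $A_*$ from \eqref{nondeg}. By \eqref{weight},
$A\ge\e^{\phi(\xi_*)/4}\ge\e^{K_j/16}$. Let $B=\int_{\xi_*}^\xi b\,\mathrm d\xi$.
Differentiating the equation of $Y$ shows that $\widetilde Y=\e^{-B/2}Y_\xi$ solves
\[
 \widetilde Y_\tau-\widetilde Y_{\xi\xi}+a\widetilde Y=0,\qquad
 a=\tfrac12B_\tau+\tfrac14b^2+\tfrac12b_\xi+\rho^2f'(Y),
\]
on the cylinder of \eqref{nondeg}. As usual, $f'(Y)$ is taken to be zero where
it is undefined. By \eqref{coefficients}, $|a|\le4^j$ and $|B|\le1$ there. We
rescale by $2^j$. By \eqref{nondeg}, Lemma~\ref{lem-prop} applies in dimension
one with an absolute $\Lambda$, and we take for $E$ a sublevel set of
$|\widetilde Y|$. Together with \eqref{interior}, this gives, at time $\tau_*$
and for small $\sigma>0$,
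\begin{equation}\label{sublevel}
 \bigl|\{\xi\in I:|Y_\xi|\le2\sigma2^jA\}\bigr|\le C\sigma^{c_1},\qquad
 \sup_I|Y_{\xi\xi}|\le C4^jA.
\end{equation}
The exponent $c_1\in(0,1]$ is absolute.

\step{Step 2. We integrate on short intervals.}
Take $\sigma=\e^{-K_j/64}$. All arguments of $f$ below lie in a range where
$|f'|\le M:=CK_j^2$, so the integrand is at most $2MZ$. We divide $I$ into at
most $3\sigma^{-2}$ intervals of length at most $\sigma^22^{-j}$. On each of
them, $Y_\xi$ varies by at most $C\sigma^22^jA$. By \eqref{sublevel}, the
intervals containing a point where $|Y_\xi|\le\sigma2^jA$ contribute at most
$CMZ\sigma^{c_1}$.

On any other interval $I'$, fix a point $\xi'$ and put $\zeta_0=\zeta(\xi')$. We
replace $\zeta$ by $\zeta_0$ and multiply the integrand by
$Y_\xi/Y_\xi(\xi')=1+O(\sigma)$. This changes the integral by at most
$CMZ\sigma|I'|$. The new integrand is $\partial_\xi\bigl(F(Y)\bigr)/Y_\xi(\xi')$,
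where
\[
 F(s)=\int_0^{\zeta_0}\bigl(f(s+\lambda)-f(s)\bigr)\,\mathrm d\lambda
 -\zeta_0\int_0^1\bigl(f(s+\lambda)-f(s)\bigr)\,\mathrm d\lambda,
 \qquad |F|\le MZ^2.
\]
Its integral over $I'$ is thus at most $2MZ^2/(\sigma A)$. The total is bounded
by $CMZ^2(\sigma^{c_1}+\sigma^{-3}A^{-1})$. Since $\sigma^{-3}A^{-1}\le\sigma$,
the lemma holds with $c_0=c_1/128$.
\end{proof}

We can now fix the remaining parameters:
\begin{equation}\label{parameters}
 \gamma=\frac{c_0}{1200(n+1)},\qquad
 R_*^2=\frac{\epsilon_0\gamma^24^{-m}}{288L_1}.
\end{equation}
From now on $R\le R_*$, which implies the earlier restrictions on $R$. Let
$\mathcal X$ be the space of continuous functions on
$\overline Q\cap\{|x|>r_*/2\}$ that vanish at $t=0$ and on $\partial\Omega$, with
locally uniform convergence. We also put
\[
 \mathcal G=Q\cap\{|x|\ge r_*,\ \xi\ge\xi_{J+m}\}.
\]

\begin{lemma}\label{lem-smoothing}
Suppose that $|\zeta|+|\nabla\zeta|\le\e^{5\gamma\phi}$ on $\mathcal G$, and put
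$\mathcal R=\bigl(f(Y+\zeta)-f(Y)-V\zeta\bigr)\mathbf1_{\mathcal G}$. There is
$z_{\mathcal R}\in\mathcal X$ such that
\[
 |z_{\mathcal R}|+|(P+V)z_{\mathcal R}-\mathcal R|\le\e^{-cJ^3}\qquad\text{in }\Ocal.
\]
\end{lemma}
\begin{proof}
Let $\Gamma$ be the heat kernel, smoothly cut off to $|x|<\varrho$,
$t<\varrho^2$. Then $P\Gamma=\delta_0+\Gamma_1$, where $\Gamma_1$ is smooth and
$|\Gamma_1|+|\nabla\Gamma_1|\le2^{CJ}$. We take
$z_{\mathcal R}=\Gamma*\mathcal R$.

Fix $(x,t)$ such that $\Pcal_\varrho(x,t)$ meets $\mathcal G$, say at a point with
$\xi\in I_j$. By \eqref{weight}, $|\zeta|+|\nabla\zeta|\le Z:=\e^{300\gamma K_j}$
on $\Pcal_\varrho(x,t)\cap\mathcal G$. At each time, every ray from the origin
meets this set in an interval. By Lemma~\ref{lem-average} and
\eqref{parameters}, the integral of $\mathcal R$ over any subinterval is at most
$\e^{-c_0K_j/2}$ in modulus.

Let $\sigma=\e^{-c_0K_j/(2n+2)}$. Time differences below $\sigma$ contribute at
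most $C\sigma K_j^2Z$ to $\Gamma*\mathcal R$. For the other times,
$|\Gamma|+|\nabla\Gamma|\le2^{CJ}\sigma^{-(n+1)/2}$. We use polar coordinates
and integrate by parts along each ray. This gives
\[
 |\Gamma*\mathcal R|+|\Gamma_1*\mathcal R|
 \le C\sigma K_j^2Z+2^{CJ}\sigma^{-(n+1)/2}\e^{-c_0K_j/2}\le\e^{-cK_j}.
\]
Since $(P+V)z_{\mathcal R}-\mathcal R=\Gamma_1*\mathcal R+Vz_{\mathcal R}$ and
$|V|\le2^{CJ}$, the lemma follows.
\end{proof}

\subsection{The linear equation with the radial potential}

We divide $\Ocal$ into $\Ocal_1=\Ocal\cap\{\xi<\xi_{J+2m}\}$ and
$\Ocal_2=\Ocal\setminus\Ocal_1$. No boundary condition is imposed at
$|x|=r_*/2$. The next lemma uses this freedom to remove a source in $\Ocal_2$
with almost no effect outside the ball.

\begin{lemma}\label{lem-shield}
If $|F|\le\mathbf1_{\Ocal_2}$, there is $z\in\mathcal X$, vanishing for
$\xi\le\xi_{J+m}$, such that
\[
 |z|\le\e^{2\gamma\phi},\qquad |(P+V)z-F|\le\e^{-cJ^2}\qquad\text{in }\Ocal.
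\]
\end{lemma}
\begin{proof}
Fix $J+2m\le j<N$ and put
\[
 F_j=F\mathbf1_{\{\xi\in I_j\}},\qquad
 \nu_j^2=\frac{\epsilon_0}2\Bigl(\frac{\gamma2^{j-m}}J\Bigr)^2.
\]
We expand $F_j$ in real orthonormal spherical harmonics. A harmonic is
\emph{low} if its eigenvalue $\mu$ for $-\Delta_{\mathbb S^{n-1}}$ satisfies
$\mu\le\nu_j^2(1-\xi_{j-m+1})^2$, and \emph{high} otherwise. The number of low
harmonics and their sup norms are at most $2^{CJ}$. Hence the high part
$F_j^{\mathrm{hi}}$ is bounded by $2^{CJ}$. When $n=1$, both harmonics are low.

\step{Step 1. We treat the low harmonics.}
Let $F_{j,\mu}(\xi,\tau)$ be the coefficient of one low harmonic, and put
$M_j=\e^{2\gamma\phi(\xi_{j-m+1})}$. We apply Proposition~\ref{prop-waves} with
$j_0=j-m$ and
\[
 G=-bp-\Bigl(\rho^2V+\frac\mu{(1-\xi)^2}\Bigr)u+M_j\rho^2F_{j,\mu}.
\]
We check \eqref{G-bound}. On $I_i$, $i\ge j-m$, we have
$1-\xi\ge2^{j-m-i}(1-\xi_{j-m+1})$. With \eqref{coefficients} and
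\eqref{parameters}, this shows that both $\mu(1-\xi)^{-2}$ and $\rho^2|V|$ are
at most $\frac12\epsilon_0J^{-2}k_i^2$. Also $|b|\le\epsilon_0J^{-2}k_i$ for large
$J$. Finally, \eqref{weight} gives $M_j\le\e^{\gamma\phi/4}$ on $I_j$, which
contains the $\xi$-support of $F_{j,\mu}$.

By \eqref{operator}, the product of $u/M_j$ and the harmonic solves the
required equation for $\xi>\xi_{j-m}$. It is bounded by
$2^{CJ}\e^{3\gamma\phi/2}$. On $I_{j-m}$, \eqref{u-bound} gives
$(|u|+|u_\xi|)/M_j\le\e^{-\gamma J^3/2}$. Cutting off inside $I_{j-m}$ therefore
produces an error at most $2^{CJ}\e^{-\gamma J^3/2}$.

\step{Step 2. We treat the high harmonics.}
Let $u$ solve $(P+V)u=F_j^{\mathrm{hi}}$ for $\xi_{j-1}<\xi<\xi_{j+2}$ and
$0<\tau<S$, with zero initial and lateral data. Since $V$ is radial, $u$
contains only high harmonics. In this region, \eqref{coefficients} and
\eqref{parameters} give
\[
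 \frac\mu{(1-\xi)^2}\ge\nu_j^2,\qquad \rho^2|V|\le\frac{\nu_j^2}4,\qquad
 |b|\le\frac{\nu_j}2.
\]
Put $\psi=\frac14\nu_j\dist(\xi,I_j)$. We test the equation, in the form
\eqref{operator}, with $\e^{2\psi}u$, using the product of $\mathrm d\xi$ and the
surface measure. Since $|2\psi'+b|\le\nu_j$, we have
$u_\xi^2+(2\psi'+b)uu_\xi\ge-\nu_j^2u^2/4$. We obtain the Agmon estimate
\[
 \frac12\frac{\mathrm d}{\mathrm d\tau}\norm{\e^\psi u}_2^2
 +\frac{\nu_j^2}2\norm{\e^\psi u}_2^2\le C\norm{\e^\psi u}_2 .
\]
Thus $\norm{\e^\psi u(\tau)}_2\le C$ for all $\tau$. Where
$\dist(\xi,I_j)\ge\ell_j/8$, we have $\psi\ge cK_j/J\ge cJ^2$. On $\Ocal$,
estimate \eqref{interior} now gives
\begin{align*}
 |u|&\le2^{CJ}&&\text{if }\dist(\xi,I_j)\le\ell_j/3,\\
 |u|+|\nabla u|&\le2^{CJ}\e^{-cJ^2}&&\text{if }\ell_j/4\le\dist(\xi,I_j)\le\ell_j/3.
\end{align*}
We cut $u$ off in the second region, with an error at most $2^{CJ}\e^{-cJ^2}$.

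It remains to sum over the low harmonics and over $j$. There are at most
$2^{CJ}$ terms, and all vanish for $\xi\le\xi_{J+m}$.
\end{proof}

For bounded $F$ on $\Ocal$, we define
\[
 \norm F_*=\norm F_{L^q(\Ocal_1)}+\e^{-J^{3/2}}\norm F_{L^\infty(\Ocal_2)}.
\]
The layer $\{0\le\xi<\xi_{J+2m}\}$ has measure at most $CJ^32^{-J}$, and
$K_j\le CJ^3$ in it. Consequently,
\begin{equation}\label{small-source}
 \norm F_*=o(1)\quad\text{if }F=0\text{ for }\xi<0,\quad
 |F|\le CJ^6\text{ on }\Ocal_1,\quad |F|\le2^{CJ}\text{ on }\Ocal_2.
\end{equation}

Let $\mathcal SF$ be the solution of $Pz=F\mathbf1_{\Ocal_1}$ in $Q$, with zero
initial and lateral data. Since $q>n+2$, both $\mathcal SF$ on $Q$ and
$\nabla\mathcal SF$ on $B_{3R}\times(0,T)$ are bounded by
$C\norm F_{L^q(\Ocal_1)}$. Choose a cutoff $0\le\chi_*(\xi)\le1$ equal to one for
$\xi\le\xi_{J+2m}$ and to zero for $\xi\ge\xi_{J+2m+1}$. The commutator
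$[P,\chi_*]$ is supported in $\Ocal_2$. Applying \eqref{small-source} to
$V\chi_*\mathcal SF+[P,\chi_*]\mathcal SF$, we get
\begin{equation}\label{exterior}
 \norm{(P+V)(\chi_*\mathcal SF)-F\mathbf1_{\Ocal_1}}_*
 \le o(1)\norm F_{L^q(\Ocal_1)}.
\end{equation}

\begin{proposition}\label{prop-linear}
For every bounded $F$ on $\Ocal$, there is $z\in\mathcal X$ with $(P+V)z=F$ in
$\Ocal$ and
\[
 |z|\le C\norm F_*\ \text{ for }\xi\le\xi_{J+m},\qquad
 |z|\le\e^{3\gamma\phi}\norm F_*\ \text{ in }\Ocal.
\]
\end{proposition}
\begin{proof}
Let $z_0$ be the sum of $\chi_*\mathcal SF$ and the function given by
Lemma~\ref{lem-shield} for $F\mathbf1_{\Ocal_2}$, after normalization. Then
\[
 |z_0|\le\bigl(C+\e^{J^{3/2}}\e^{2\gamma\phi}\mathbf1_{\{\xi>\xi_{J+m}\}}\bigr)\norm F_*.
\]
By \eqref{exterior} and Lemma~\ref{lem-shield}, the bounded residual
$F-(P+V)z_0$ has norm at most
\[
 \bigl(o(1)+C\e^{J^{3/2}-cJ^2}\bigr)\norm F_*\le\tfrac12\norm F_*.
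\]
We repeat the construction on the residual. The resulting series converges
uniformly and has the stated bounds.
\end{proof}

\subsection{Proof of the concentration theorem}

\begin{proof}[Proof of Theorem~\ref{thm-conc}]
\mbox{}\par
\step{Step 1. We formulate a fixed point problem.}
We look for $y=\bar y+Y+z$ in $\{|x|>r_*\}$, with source $\bar h-h_B$. By
\eqref{Y-eq}, it suffices to solve $(P+V)z=\mathcal N(z)$ in $\Ocal$, where
\[
 \mathcal N(z)=\mathbf1_{\{|x|\ge r_*\}}
 \bigl[Vz-f(\bar y+Y+z)+f(\bar y)+f(Y)-f(0)-g_Y-h_B\bigr].
\]
Let $\beta>0$ be at least twice the Lipschitz constant of $f$ on
$\{|s|\le\norm{\bar y}_\infty+1\}$. Let $\mathcal K$ be the set of
$z\in\mathcal X$ such that
\[
 |z|\le\varepsilon\e^{\beta(t-T)}\ \text{ for }\xi<\xi_{J+m},\qquad
 |z|\le\e^{3\gamma\phi},\quad|Pz|\le\e^{4\gamma\phi}\ \text{ in }\Ocal.
\]
It is convex, and it is compact by parabolic regularity. The map
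\[
 \mathcal T(z)=\{z'\in\mathcal K:(P+V)z'=\mathcal N(z)\text{ in }\Ocal\}
\]
has convex values. Its graph is closed, because convergence in $\mathcal K$
implies bounded pointwise convergence of $\mathcal N(z)$.

\step{Step 2. We show that the values are nonempty.}
Let $z\in\mathcal K$ and $\zeta=\bar y+z$. By \eqref{interior},
$|\zeta|+|\nabla\zeta|\le\e^{5\gamma\phi}$ on $\mathcal G$. With $\mathcal R$ as
in Lemma~\ref{lem-smoothing}, we write
\[
 \mathcal N(z)=F_0-\mathcal R+F_1,\qquad
 F_0=\mathbf1_{\{\xi<0,\ |x|\ge r_*\}}\bigl(f(\bar y)-f(\bar y+z)\bigr).
\]
The term $F_1$ vanishes for $\xi<0$ and for $|x|<r_*$. For
$0\le\xi<\xi_{J+m}$, we have $V=0$ and $|\zeta|\le C$, so
\eqref{coefficients} gives $|F_1|\le CJ^6$. On $\mathcal G$,
\[
 F_1=-V\bar y+f(\bar y)-f(0)-h_B,
\]
which is at most $CK_j^2$ on $I_j$. Hence $\norm{F_1}_*=o(1)$ by
\eqref{small-source}.

Next, $|F_0|\le\frac\beta2\varepsilon\e^{\beta(t-T)}$. The maximum principle gives
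$|\mathcal SF_0|\le\frac12\varepsilon\e^{\beta(t-T)}$. By \eqref{exterior} and
Lemma~\ref{lem-smoothing}, the function
\[
 F_2=\mathcal N(z)-(P+V)(\chi_*\mathcal SF_0-z_{\mathcal R})
\]
satisfies $\norm{F_2}_*=o(1)$, uniformly in $z\in\mathcal K$. Let $z_2$ be the
solution given by Proposition~\ref{prop-linear} for $F_2$, and put
$z'=\chi_*\mathcal SF_0-z_{\mathcal R}+z_2$. Then $(P+V)z'=\mathcal N(z)$.
Moreover,
\[
 |z'|\le\tfrac12\varepsilon\e^{\beta(t-T)}+o(1)\ \text{ for }\xi<\xi_{J+m},
 \qquad |z'|\le1+o(1)\e^{3\gamma\phi}\ \text{ in }\Ocal.
\]
Finally, \eqref{coefficients} gives
$|Pz'|\le|Vz'|+|\mathcal N(z)|\le2^{CJ}\e^{3\gamma\phi}$. Thus
$z'\in\mathcal T(z)$ for large $J$.

\step{Step 3. We define the trajectory.}
Let $z$ be a fixed point, given by Kakutani's theorem. Choose a smooth radial
cutoff $\chi_0$ at scale $r_*$, equal to one for $|x|\ge r_*$ and to zero for
$|x|\le3r_*/4$. Set
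\[
 y=\bar y+\chi_0(Y+z),\qquad h=Py+f(y).
\]
Then $h=\bar h-h_B$ for $|x|>r_*$, which gives the required support properties.
At $t=0$ and $t=T$ we have $\xi<0$ for $|x|>r_*/2$, so $Y=0$ there. Hence
$y(0)=\bar y(0)$ and $|y(T)-\bar y(T)|\le\varepsilon$. By \eqref{interior},
\eqref{weight} and \eqref{rstar},
\[
 \norm y_\infty+\norm h_\infty\le2^{CJ}\e^{2\phi(\xi_N)}\le\e^{200K_N}
 \le\exp(2^{19J})\le\exp(r_*^{-1/20}).
\]
Since $r_*\to0$ as $J\to\infty$, the theorem is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} S. Ani\c ta and D. Tataru, \emph{Null controllability for the
dissipative semilinear heat equation}, Appl. Math. Optim. \textbf{46} (2002),
97--105.

\bibitem{AEWZ} J. Apraiz, L. Escauriaza, G. Wang and C. Zhang,
\emph{Observability inequalities and measurable sets}, J. Eur. Math. Soc.
\textbf{16} (2014), 2433--2475.

\bibitem{Ba} V. Barbu, \emph{Exact controllability of the superlinear heat
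equation}, Appl. Math. Optim. \textbf{42} (2000), 73--89.

\bibitem{Co} J.-M. Coron, \emph{Control and Nonlinearity}, Math. Surveys
Monogr. 136, Amer. Math. Soc., 2007.

\bibitem{DZZ} T. Duyckaerts, X. Zhang and E. Zuazua, \emph{On the optimality of
the observability inequalities for parabolic and hyperbolic systems with
potentials}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{25} (2008),
1--41.

\bibitem{EFV} L. Escauriaza, F. J. Fern\'andez and S. Vessella, \emph{Doubling
properties of caloric functions}, Appl. Anal. \textbf{85} (2006), 205--223;
arXiv:math/0611462.

\bibitem{FC} E. Fern\'andez-Cara, \emph{Null controllability of the semilinear
heat equation}, ESAIM Control Optim. Calc. Var. \textbf{2} (1997), 87--103.

\bibitem{FCZ} E. Fern\'andez-Cara and E. Zuazua, \emph{Null and approximate
controllability for weakly blowing up semilinear heat equations}, Ann. Inst.
H. Poincar\'e Anal. Non Lin\'eaire \textbf{17} (2000), 583--616.

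\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of
Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{LB} K. Le Balc'h, \emph{Global null-controllability and
nonnegative-controllability of slightly superlinear heat equations}, J. Math.
Pures Appl. \textbf{135} (2020), 103--139; arXiv:1810.12232.

\bibitem{Me} V. Z. Meshkov, \emph{On the possible rate of decay at infinity of
solutions of second order partial differential equations}, Math. USSR-Sb.
\textbf{72} (1992), 343--361.

\bibitem{SU} J. Sylvester and G. Uhlmann, \emph{A global uniqueness theorem for
an inverse boundary value problem}, Ann. of Math. \textbf{125} (1987), 153--169.

\bibitem{Ve} I. N. Vekua, \emph{Generalized Analytic Functions}, Pergamon
Press, 1962.

\bibitem{WZ} M. Wang and C. Zhang, \emph{Observability from measurable sets for
heat equations with bounded space-time potentials}, arXiv:2611.16811, 2026.

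\bibitem{Zh} X. Zhu, \emph{Observability from measurable sets for
one-dimensional heat equations with bounded spacetime potentials},
arXiv:2610.05704, 2026.

\end{thebibliography}

\end{document}
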